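\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\HMfrom}{\widehat{HM}}
\newcommand{\HMred}{HM^{\mathrm{red}}}

\begin{document}

\title{Exotic pairs with no $h$-cobordism of complexity $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct pairs of homeomorphic, closed, simply connected $4$-manifolds such that \emph{every} $h$-cobordism between them has Morgan--Szab\'o complexity at least $4$. The manifolds are symplectic homotopy $K3$ surfaces. More generally, for every $k$ there is such a pair which cannot be related by twisting $k$ disjoint copies of the protocork of complexity $2$. In particular no boundary sum of Akbulut corks and their mirrors is universal. The obstruction is a bound on the intersection number of a basic class of one manifold with a basic class of the other.
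\end{abstract}

\maketitle

\section{Statement of results.}

Let $X_0,X_1$ be homeomorphic, closed, simply connected $4$-manifolds. The complexity $\cC(Z)$ of an $h$-cobordism $Z:X_0\to X_1$ is the least number of excess intersections between belt spheres of $2$-handles and attaching spheres of $3$-handles \cite{MS}. It is even, and it vanishes only for products. The distance between the two smooth structures is measured by
\[
\cC(X_0,X_1):=\min_Z\cC(Z),
\]
which is at least $2$ for an exotic pair. The lower bounds in \cite{MS,Ladu3} apply to specially chosen $h$-cobordisms and do not bound this minimum. As far as we know, no closed simply connected pair with $\cC(X_0,X_1)>2$ has appeared in the literature. We give an obstruction which can be tested against all $h$-cobordisms at once.

Let $(P_0,\tau)$ be the protocork of complexity $2$ \cite{Ladu1,Ladu3}. Call $X_1$ a \emph{$k$-fold twist} of $X_0$ if it is obtained by removing $k$ disjoint copies of $P_0$ and regluing each of them by $\tau$. A twist identifies the two intersection lattices. The ends of an $h$-cobordism of complexity $2$ are related by a $1$-fold twist \cite[Sec.~6.1]{Ladu3}.

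\begin{theorem}\label{thm:inequality}
Let $X_0$ be a closed spin $4$-manifold of Seiberg--Witten simple type, with $H_1(X_0)=0$ and $b^+(X_0)>1$. Let $X_1$ be a $k$-fold twist of $X_0$. Then
\[
|K_0\cdot K_1|\leq 2\chi(X_0)+3\sigma(X_0)+8k
\]
for every basic class $K_0$ of $X_0$ and every basic class $K_1$ of $X_1$.
\end{theorem}

There are pairs for which no identification of the lattices satisfies this inequality. This gives our main result.

\begin{theorem}\label{thm:pairs}
For every $g\geq1$ there are symplectic $4$-manifolds $X_0^g,X_1^g$, homeomorphic to the $K3$ surface and each with $(2g+1)^3$ basic classes, with the following properties.
\begin{enumerate}
\item If $2k<g^2$, then $X_1^g$ is not diffeomorphic to a $k$-fold twist of $X_0^g$.
\item If $g\geq2$, then every $h$-cobordism from $X_0^g$ to $X_1^g$ has complexity at least $4$.
\end{enumerate}
\end{theorem}

Our second application concerns corks. A cork is \emph{universal} if its twists relate every exotic pair of closed simply connected $4$-manifolds. It is \emph{supported by $P_0$} if its twist can be performed by twisting a copy of $P_0$ inside it. Examples are the Akbulut cork, the second cork discussed in \cite[Sec.~1]{Ladu3}, and their mirrors.

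\begin{corollary}\label{cor:corks}
If $2k<g^2$, then $X_1^g$ cannot be obtained from $X_0^g$ by twisting $k$ disjoint corks supported by $P_0$. In particular, no boundary sum of such corks is universal.
\end{corollary}

\subsection{Further comments and related work.}
Morgan and Szab\'o \cite{MS} found $h$-cobordisms of unbounded complexity from rational surfaces to themselves; see \cite{Schwartz} for upper bounds. Ladu \cite{Ladu3} found such $h$-cobordisms between exotic pairs. Both arguments need $b^+=1$, and use an isometry chosen to change Seiberg--Witten invariants of positive dimension. In our examples all invariants of positive dimension vanish.

In \cite{Ladu2}, Ladu proved that the complexity of pairs is unbounded for manifolds with boundary. He also proved that a cork is not universal if its difference element vanishes for one of its two orientations, which covers the Akbulut cork. That argument does not allow the cork and its mirror to be used together. We do not prove that $\cC(X_0,X_1)$ is unbounded for closed pairs, and we do not settle whether a universal cork exists.

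The proof of Theorem~\ref{thm:inequality} has two parts. First we embed $Y=\partial P_0$ in the elliptic surface $E(3)$. Using Ladu's computation of the Floer homology of $Y$, we show that the relative invariants of one side $W$ span the group containing the difference element. Replacing copies of $P_0$ by $W$ then produces a single manifold in which $K_0$ and $K_1$ both give basic classes.

The second part is a constraint on two basic classes of one manifold, Claim~\ref{claim:edges}. In the symplectic case, constraints of this kind come from the work of Taubes \cite{Taubes}. Our auxiliary manifold has no evident symplectic structure, so we give a proof with $U(2)$-monopoles. Localization on a space of non-abelian monopoles is the idea of Pidstrigach--Tyurin \cite{PT}, developed by Feehan--Leness \cite{FL} and others, and the use of a large self-dual perturbation is due to Taubes. Our equations are a Riemannian version of the vortex equations of \cite{OT,HT}. On algebraic surfaces their counterpart is a Quot scheme, whose invariants are computed by products of Seiberg--Witten invariants \cite{OP,Lim}. The perturbations are modelled on those of \cite{Donaldson,Kronheimer}, and the finite-dimensional approximation on \cite{BF}.

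\subsection{Structure of the paper.}
Section~\ref{sec:notation} fixes notation and lists the results we quote. In Section~\ref{sec:E3} we construct $W$. In Section~\ref{sec:inequality} we prove Theorem~\ref{thm:inequality} assuming Claim~\ref{claim:edges}, which is proved in Section~\ref{sec:monopoles}. Theorem~\ref{thm:pairs} is proved in Section~\ref{sec:K3} and Corollary~\ref{cor:corks} in Section~\ref{sec:corks}. The appendix contains a lemma in obstruction theory.

\section{Notation conventions.}\label{sec:notation}

Manifolds are smooth, connected and oriented. Singular homology has integer coefficients unless stated otherwise, and Floer homology has rational coefficients. We omit Poincar\'e duality from the notation.

Let $X$ be closed with $H_1(X)=0$ and $b^+(X)>1$. We identify spin$^c$ structures with characteristic classes $K$, and write $d(K)=(K^2-2\chi-3\sigma)/4$. The class $K$ is \emph{basic} if the integer $SW_X(K)$ is non-zero. The basic classes form a finite set invariant under $K\mapsto-K$. The manifold has \emph{simple type} if $d(K)=0$ for all of them. We use the adjunction inequality in the following form \cite[Thm.~1.1]{OS}. If $K$ is basic and $\Sigma\subset X$ is a surface of positive genus with $[\Sigma]\neq0$ and $\Sigma^2\geq0$, then
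\begin{equation}\label{eq:adjunction}
|K\cdot\Sigma|+\Sigma^2+2d(K)\leq 2g(\Sigma)-2.
\end{equation}

Let $N$ be the plumbing of two spheres $A,B$ with trivial normal bundles, meeting in three points with signs $(\varepsilon_1,\varepsilon_2,\varepsilon_3)=(+,+,-)$, and let $Y=\partial N$. Surgery on $B$ gives $P_0$. Surgery on $A$ gives a second filling $P_1$ of $Y$, which is $P_0$ attached by $\tau$. The plumbing has an orientation reversing diffeomorphism preserving each sphere. Hence $Y\cong-Y$, and the orientation of a twisted copy of $P_0$ is irrelevant.

The map $H_1(Y)\to H_1(P_i)\cong\Z^2$ is an isomorphism and $H_2(P_i)=H_3(P_i)=0$ \cite{Ladu1}. Let $M$ be the common complement of the protocorks in a twist from $X_0$ to $X_1$. By Mayer--Vietoris, $H_1(X_i)=H_1(M)$ and $H_2(X_i)=H_2(M)/H_2(\partial M)$. This is the identification used in Theorem~\ref{thm:inequality}.

For a filling $D$ of $Y$ with a spin$^c$ structure $\mathfrak s$, write $\phi(D,\mathfrak s)\in\HMfrom_\bullet(Y)$ for its relative invariant. It lies in the reduced subgroup $\HMred(Y)$ if $b^+(D)>0$. Put $x_i=\phi(P_i)\in\HMfrom_{-1}(Y)$. We quote three facts.
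\begin{enumerate}
\item[(F1)] With suitable signs, $\Delta=x_1-x_0$ lies in $\HMred_{-1}(Y)$ \cite[Thm.~1.1]{Ladu1}.
\item[(F2)] $\HMred(Y)$ is supported in the torsion spin$^c$ structure and in degrees $-1$ and $-2$, with dimension at most $2$ in each \cite[Thm.~1.1, Prop.~3.4]{Ladu3}.
\item[(F3)] Let $X=M\cup_YD$. Suppose that $b^+(M)>1$, or that both pieces have $b^+>0$. Then the sum of $SW_X$ over the spin$^c$ structures restricting to $\mathfrak t$ on $M$ and to $\mathfrak s$ on $D$ is $\pm f_{\mathfrak t}(U^{d/2}\phi(D,\mathfrak s))$. Here $\mathfrak t$ is torsion on $Y$, $d$ is the common formal dimension, and $f_{\mathfrak t}$ is a linear functional depending only on $(M,\mathfrak t)$, defined on $\HMfrom_\bullet(Y)$ in the first case and on $\HMred(Y)$ in the second \cite[Secs.~3.5, 3.6, 27.4]{KM}.
\end{enumerate}
By (F2) we have $U\Delta=0$, so twists preserve simple type.

\section{Embedding $Y$ in $E(3)$.}\label{sec:E3}

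Let $\Pi$ be a pair of pants, with boundary circles $\partial_j\Pi$. Then $Y=Y_A\cup Y_B$, where each piece is a copy of $\Pi\times S^1$. They are glued along three tori $T_j=\partial_j\Pi\times S^1$ by the matrices $\varepsilon_j\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. The tori $T_j$ generate $H_2(Y)$.

\begin{proposition}\label{prop:W}
There is a simply connected filling $W$ of $Y$ and a class $u\in H_2(W)$ such that:
\begin{enumerate}
\item $u^2=2$, and $u$ is represented by an embedded surface of genus $3$;
\item $u$ is characteristic, and $\phi(W,u),\phi(W,-u)$ is a basis of $\HMred_{-1}(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The embedding.} Let $E_j\to D^2$, $j=1,2,3$, be copies of the complement of a regular fiber neighbourhood in $E(1)$. Form
\[
V=(\Pi\times S^1\times S^1)\cup E_1\cup E_2\cup E_3,
\]
identifying the fiber of $E_j$ with $\partial_j\Pi\times S^1$, and $\partial D^2$ with the last circle. Every orientation preserving diffeomorphism of $\partial E_j$ extends over $E_j$ \cite[Thm.~8.3.11]{GS}. So we get the same manifold if we match the fibers with $S=\{p\}\times S^1\times S^1$ instead. Thus $V\cong E(3)$ with fiber $S$, and the basic classes of $V$ are $\pm S$.

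The monodromy of $E_j$ is $(aba)^4$, where $a,b$ are the Dehn twists along the two factors of the fiber. With $J=\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$ we have $\{aba,(aba)^3\}=\{J,-J\}$. Place either three or nine singular fibers over the upper half of $D^2$, so that their monodromy is $\varepsilon_jJ$, and place the others over the lower half. Let $W^\pm\subset V$ be the part over the upper, respectively lower, halves of the last circle and of the three discs.

The common boundary of $W^+$ and $W^-$ consists of two copies of $\Pi\times S^1$ glued by the matrices $\varepsilon_jJ$. After reversing the circle in the second copy, we recognize $Y$. Each half of $E_j$ contains both vanishing cycles, so $W^\pm$ is simply connected. Counting singular fibers gives $\chi(W^\pm)\in3\Z$.

\emph{Intersection numbers.} Let $R\subset V$ be a closed surface meeting $Y$ transversely in a null-homologous link. Capping $R\cap W^\pm$ with a $2$-chain in $Y$ gives a class $r^\pm\in H_2(W^\pm)$, dual to the restriction of $[R]$. If $R'$ is a second such surface, disjoint from $R$, then
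\[
r^+\cdot r'^+=-r^-\cdot r'^-=\pm\operatorname{lk}(R\cap Y,R'\cap Y).
\]
Curves $\gamma,\gamma'\subset Y$ which bound surfaces $D,D'$ in $N$ are null-homologous in $Y$, and
\[
\operatorname{lk}(\gamma,\gamma')=D\cdot D'-(D\cdot A)(D'\cdot B)-(D\cdot B)(D'\cdot A).
\]

The torus $S$ meets $Y$ in a fiber $h_A$ of $Y_A$ and a fiber $h_B$ of $Y_B$. These bound normal discs in $N$. So $\operatorname{lk}(h_A,h_B)=\pm1$, while parallel fibers have linking number zero. Hence the classes $u^\pm$ defined by $S$ have squares $2$ and $-2$, in some order.

Next take the tori $R_j=\partial_j\Pi\times\{\mathrm{pt}\}\times S^1$, pushed slightly into $\Pi\times S^1\times S^1$. We have $R_j\cap Y=a_j-b_j$, where $a_j$ and $b_j$ bound discs parallel to $A$ and to $B$ near the $j$th plumbing point. Thus $\operatorname{lk}(a_i,b_j)=\varepsilon_j\delta_{ij}-\varepsilon_i\varepsilon_j$, and curves of the same letter have linking number zero. It follows that $(r_1^\pm)^2=0$ and $|r_1^\pm\cdot r_2^\pm|=2$. So both $W^+$ and $W^-$ have $b^+>0$.

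Let $(W,u)$ be the side on which $u^2=2$, and let $(W',u')$ be the other side. Since $Y\cong-Y$, we may regard $W$ as a filling of $Y$.

\emph{The surface.} The boundary of a horizontal copy of $\Pi$ in $Y_B$ consists of three fibers of $Y_A$, with signs $+,+,-$. Join two of opposite sign by a vertical annulus in $Y_A$, and join the third to $h_A$ by another. This gives a surface $F_A\subset Y$ of genus one, bounded by $h_A$ and meeting $h_B$ once. Define $F_B$ symmetrically. Push $F_A$ to depth $1$ and $F_B$ to depth $2$ in a collar of $\partial W$, and use them to cap off the annulus $S\cap W$. The result has genus $2$ and one double point, where $F_B$ meets the cylinder over $h_A$. Resolving the double point gives a surface of genus $3$, whose class we take as $u$.

\emph{The invariants.} The class $u$ is the restriction of $S$, so it is characteristic. The elements $\phi(W,\pm u)$ are reduced. Apply (F3) to $V=W'\cup_YW$. Since $u,u'\neq0$ and the only basic classes are $\pm S$, the matrix $\big(f_{\pm u'}(\phi(W,\pm u))\big)$ is diagonal and invertible. So the two elements are linearly independent.

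They have the same degree $e$, which is $-1$ or $-2$ by (F2). Compare them with $x_0$ using the degree formula \cite[Sec.~28.3]{KM} and $\chi(P_0)=-1$:
\[
4(e+1)=u^2-2\chi(W)-3\sigma(W)+2\chi(P_0)=-2\chi(W)-3\sigma(W).
\]
The right side is divisible by $3$, so $e=-1$. By (F2) the two elements form a basis.
\end{proof}

\section{Proof of Theorem~\ref{thm:inequality}.}\label{sec:inequality}

In the next section we will prove the following.

\begin{claim}\label{claim:edges}
Let $X$ be a closed $4$-manifold of simple type, with $H_1(X)=0$ and $b^+(X)>1$. If $K$ and $K-2\delta$ are the ends of an edge of the convex hull of the basic classes, then $\delta^2\geq-1$.
\end{claim}

Let $M$ be the common complement of the $k$ protocorks in $X_0$ and $X_1$.

\begin{lemma}\label{lem:common}
Each boundary component of $M$ can be filled with $P_0$, $P_1$ or $W$ so that the resulting manifold $\tilde X$ has basic classes $\tilde K_0,\tilde K_1$ with the following property: $\tilde K_i$ restricts to $K_i$ on $M$, and to $u$ or $-u$ on every copy of $W$.
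\end{lemma}

\begin{proof}
We choose the fillings one at a time. Suppose that the first $j-1$ have been chosen so that, for $i=0,1$, a basic class with the required restrictions exists when all the remaining components are filled with $P_i$. This holds for $j=1$.

Restrict this class to the complement of the $j$th filling, and let $f_i$ be the functional given by (F3), with the power of $U$ included. Then $f_i(x_i)\neq0$. If $f_1(x_0)\neq0$, choose $P_0$. If $f_0(x_1)\neq0$, choose $P_1$. Otherwise $f_0(\Delta)$ and $f_1(\Delta)$ are both non-zero. By (F1) and Proposition~\ref{prop:W}, each $f_i$ is then non-zero on $\phi(W,u)$ or on $\phi(W,-u)$, and we choose $W$. In each case (F3) gives the inductive hypothesis for $j+1$.
\end{proof}

We have $H_1(\tilde X)=0$ and $b^+(\tilde X)>1$. Suppose that $m\leq k$ copies of $W$ were used, and let $M'$ be their complement. Denote their classes by $u_1,\dots,u_m$, with signs chosen so that $\tilde K_0\cdot u_i=2$, and put $\bar u=\sum u_i$. After subtracting a sum $\sum\pm u_i$, each $\tilde K_i$ is dual to a class in $H_2(M')$. Therefore
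\begin{equation}\label{eq:products}
\tilde K_0^2=K_0^2+2m,\qquad \tilde K_0\cdot\tilde K_1\geq K_0\cdot K_1-2m.
\end{equation}

If $m=0$, then $\tilde X$ is a twist of $X_0$, so it has simple type. Suppose $m>0$. The tori $T_j$ in the boundary of a copy of $W$ are non-zero in $H_2(\tilde X)$, because both sides of that boundary have $H_1=0$. By \eqref{eq:adjunction}, $\tilde X$ has simple type, and every basic class $K$ satisfies
\[
K\cdot T_j=0,\qquad |K\cdot u_i|\leq2.
\]

The manifold $M'$ lies in a twist of $X_0$, so it is spin. Hence $w_2(\tilde X)-\bar u$ vanishes mod $2$ on $M'$ and on each copy of $W$. By Mayer--Vietoris it is a sum of tori $T_j$. Consequently, whenever $K$ and $K-2\delta$ are basic,
\begin{equation}\label{eq:parity}
\delta^2\equiv\delta\cdot\bar u\pmod 2.
\end{equation}

Let $\mathcal P$ be the convex hull of the basic classes of $\tilde X$. Let $G$ be the face on which $\bar u$ takes its maximum value $2m$; it contains $\tilde K_0$. Take a vertex $K$ of $G$, and an edge of $\mathcal P$ from $K$ to $K-2\delta$. The two ends have the same square, so $K\cdot\delta=\delta^2$. Also $\delta\cdot\bar u\geq0$. Claim~\ref{claim:edges} and \eqref{eq:parity} show that
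\[
(K+\bar u)\cdot\delta=\delta^2+\delta\cdot\bar u
\]
is even and at least $-1$, hence non-negative. So the linear function $(K+\bar u)\cdot(-)$ does not increase along any edge leaving $K$, and therefore attains its maximum over $\mathcal P$ at $K$. Evaluating at $\tilde K_1$ gives
\[
K\cdot\tilde K_1\leq K^2+2m-\bar u\cdot\tilde K_1\leq\tilde K_0^2+4m.
\]
The class $\tilde K_0$ is a convex combination of the vertices of $G$, so $\tilde K_0\cdot\tilde K_1\leq\tilde K_0^2+4m$. By \eqref{eq:products}, $K_0\cdot K_1\leq K_0^2+8k$. Since $K_0^2=2\chi+3\sigma$ and $-K_1$ is also basic, the theorem follows. \qed

\section{$U(2)$-monopoles and the proof of Claim~\ref{claim:edges}.}\label{sec:monopoles}

\subsection{Reduction to an exchange property.}

\begin{proposition}\label{prop:exchange}
Let $X$ be closed, with $H_1(X)=0$ and $b^+(X)>1$. Let $K$ and $K'=K-2\delta$ be basic classes with $d(K)=d(K')=0$. Let $x\in H^2(X)$ satisfy $n:=-x\cdot\delta>0$. Then there is $v\neq0$ in $H^2(X)$ such that $v\cdot(x+v)\geq0$ and both $K+2v$ and $K'-2v$ are basic.
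\end{proposition}

\begin{proof}[Proof of Claim~\ref{claim:edges}]
Suppose $\delta^2\leq-2$, and let $n\geq1$ be the divisibility of $\delta$. Since $n^2$ divides $\delta^2$, we have $n<-\delta^2$. Choose $x$ with $x\cdot\delta=-n$, and let $v$ be given by the proposition. The midpoint of $K+2v$ and $K'-2v$ lies on the edge, so both classes lie on the edge. As $\delta^2\neq0$, the only points of the edge with square $K^2$ are its ends. By simple type, $v=-\delta$. But then $v\cdot(x+v)=n+\delta^2<0$.
\end{proof}

For the rest of the section we assume that no such $v$ exists. We will build a compact moduli space with a circle action whose fixed points contradict the localization formula.

\subsection{The equations.}
Fix a metric and a non-zero harmonic self-dual form $\omega$. Let $S_1^\pm,S_2^\pm$ be the spinor bundles of the classes $K-2x$ and $K'$, with fixed spin$^c$ connections. For $\ell\geq0$, let $E_\ell$ be the $U(2)$-bundle with $c_1=x$ and $c_2=-\ell$. We call $\ell$ the \emph{level}.

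A configuration consists of a unitary connection $A$ on some $E=E_\ell$ and a pair $\Phi=(\Phi_1,\Phi_2)$, where $\Phi_i$ is a section of $S_i^+\otimes E$. Configurations are of class $L^p_1$ for a fixed $p>4$, and the gauge group consists of all unitary $L^p_2$ automorphisms of $E$. Unlabelled norms are $L^2$ norms.

Normalize Clifford multiplication $\rho$ so that the Weitzenb\"ock formula reads
\[
D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R+\rho(F_A^+),
\]
with $\mathcal R$ independent of $A$. Define $\mu(\Phi)\in\Lambda^+\otimes\mathfrak u(E)$ by $\langle\mu(\Phi),\eta\rangle=\langle\rho(\eta)\Phi,\Phi\rangle$. For $r>0$ set
\[
\fF(A,\Phi)=\big(F_A^+-\mu(\Phi)+ir\omega\otimes1,\ D_A\Phi\big).
\]

A configuration is \emph{split} if $E=L_1\oplus L_2$ with each $L_i$ parallel and $\Phi_i$ valued in $L_i$. Its \emph{type} is $v=-c_1(L_2)$, and its level is then $v\cdot(x+v)$. On split configurations of type $v$, the equation $\fF=0$ is a pair of uncoupled, perturbed Seiberg--Witten equations, for the classes $K+2v$ and $K'-2v$.

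The map $\mu$ is not proper, so the usual bound on $\Phi$ is not available. The next lemma isolates a bounded part of the solution space.

\begin{lemma}\label{lem:gap}
There are $r,R>0$ such that, at every level:
\begin{enumerate}
\item every split zero of $\fF$ has $\|\Phi\|^2\leq R$;
\item every zero of $\fF$ with $\|\Phi\|^2\leq R$ has $\|\Phi\|^2<R$, and the section $\Phi_1\wedge\Phi_2$ of $S_1^+\otimes S_2^+\otimes\Lambda^2E$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The $L^2$ product of $F_A^+$ with $i\omega\otimes1$ is a fixed multiple of $x\cdot[\omega]$. So at a zero of $\fF$ the Weitzenb\"ock formula gives
\begin{equation}\label{eq:energy}
\|\nabla_A\Phi\|^2+\|F_A^+\|^2\leq C(\|\Phi\|^2+r),
\end{equation}
with $C$ independent of $r$ and $\ell$. For split configurations $|\mu(\Phi)|\geq c|\Phi|^2$, hence $\|\Phi\|^2\leq C'(\|F_A^+\|+r)$. Together with \eqref{eq:energy}, this gives $\|\Phi\|^2\leq C_1r$ for $r\geq1$.

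Consider a point where $\omega\neq0$. Use the eigenlines of $\rho(i\omega)$ to write $\Phi=(\alpha,\beta)$ with $\alpha,\beta\in\operatorname{Hom}(\C^2,E)$, the $i$th columns coming from $\Phi_i$. The equation $\mu(\Phi)=i\omega\otimes1$ reads
\[
\alpha\alpha^*-\beta\beta^*=\kappa|\omega|\cdot1,\qquad\alpha\beta^*=0,
\]
for a universal constant $\kappa>0$. The first equation makes $\alpha$ invertible, and then the second gives $\beta=0$. So every solution has
\begin{equation}\label{eq:vacuum}
|\Phi|^2=2\kappa|\omega|,\qquad\Phi_1\wedge\Phi_2\neq0.
\end{equation}

Enlarge $C_1$ so that $C_1>2\kappa\|\omega\|_{L^1}$, and put $R=C_1r$. Then (1) holds. Suppose that (2) fails for a sequence of zeros with $r_j\to\infty$, and denote the rescaled spinors $\Phi/\sqrt{r_j}$ by $\Psi_j$. By \eqref{eq:energy} and Kato's inequality, $|\Psi_j|$ is bounded in $L^2_1$, and $\mu(\Psi_j)\to i\omega\otimes1$ in $L^2$. Pass to a subsequence along which $|\Psi_j|$ converges in $L^2$, and $|\Psi_j|$ and $\mu(\Psi_j)$ converge almost everywhere.

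By unique continuation, $\omega\neq0$ almost everywhere. At almost every point, therefore, the sequence $\Psi_j$ is bounded, and its limit points in unitary frames satisfy \eqref{eq:vacuum}. Hence $\|\Psi_j\|^2\to2\kappa\|\omega\|_{L^1}<C_1$, and the wedge product is non-zero for large $j$. This is a contradiction.
\end{proof}

Fix these $r$ and $R$. We say that $(A_j,\Phi^j)$ converges \emph{weakly} to $(A,\Phi)$, possibly of another level, if $\sup|\Phi^j|$ is bounded and the following holds outside a finite set $\Sigma\subset X$: after applying bundle isomorphisms, the sequence converges weakly in $L^p_{1,\mathrm{loc}}$, and hence locally uniformly.

\begin{lemma}\label{lem:compactness}
Consider a sequence of configurations with $\|\Phi\|^2\leq R$ and with $\|\fF\|_{L^\infty}$ bounded. Then a subsequence has constant level $\ell$ and converges weakly to a configuration of level $\ell'\geq\ell$. If $\ell'=\ell$, one can take $\Sigma=\emptyset$.
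\end{lemma}

\begin{proof}
The hypotheses give $|D_A\Phi|\leq C$ and $\langle\rho(F_A^+)\Phi,\Phi\rangle\geq-C|\Phi|^2$. Put $h=\max(|\Phi|,1)$, and test the weak form of the Weitzenb\"ock formula against $h^{2b}\Phi$, for $b\geq0$. By Kato's inequality,
\[
(1+2b)\int h^{2b}|dh|^2\leq C\int h^{2b+2}+Cb\int h^{2b}|dh|.
\]
Thus $\|h^{b+1}\|_{L^2_1}\leq C(b+1)\|h^{b+1}\|$ with $C$ independent of $b$. Moser iteration now bounds $\sup|\Phi|$, and hence $\sup|F_A^+|$. By the Chern--Weil formula, $\|F_A^-\|^2-\|F_A^+\|^2$ equals a constant minus $8\pi^2\ell$. So $\ell$ and $\|F_A\|$ are bounded.

The rest is Uhlenbeck's compactness theorem for connections with $\|F_A\|$ and $\|F_A^+\|_{L^\infty}$ bounded; see \cite[Sec.~4.4]{DK}, and \cite[Sec.~3]{Kronheimer} for bounded perturbations. We recall the steps. Away from the finite set $\Sigma$ where curvature concentrates, Coulomb gauges \cite{U82} and the elliptic estimates for $d^*\oplus d^+$ and $D_A$ give local $L^p_1$ bounds. The limit connection has $L^2$ curvature, so it extends across $\Sigma$ as an $L^2_1$ connection \cite{U85}. The same estimates show that the limit configuration is of class $L^p_1$. Since $F^+$ is bounded, the curvature lost at $\Sigma$ is anti-self-dual. So $c_1$ is unchanged, and $c_2$ decreases strictly if $\Sigma\neq\emptyset$.
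\end{proof}

\subsection{Perturbations.}
From now on a configuration $\xi=(A,\Phi,z)$ also includes a number $z\in\C$. For an integer $q\geq1$, to be chosen later, define
\[
\fG(\xi)=\big(\fF(A,\Phi),\ z^q,\ 0\big),
\]
where the last component lies in $\C^{n-1}$. Let $S^1$ act with weight one on $\Phi_2$, on $S_2^-\otimes E$ and on $\C^{n-1}$. Then $\fG$ is equivariant.

We compute its index modulo gauge. The operator $d_A^*\oplus d_A^+$ on $\mathfrak u(E_\ell)$ has index $-2x^2-8\ell-4(1+b^+)$. At level zero, the Dirac operator has the index of the sum of the operators for $K$, $K-2x$, $K'$ and $K'+2x$. Since $d(K)=d(K')=0$, its complex index at level $\ell$ is $2(1+b^+)+x^2+n+2\ell$. Subtracting the real dimension of $\C^{n-1}$, we obtain
\begin{equation}\label{eq:index}
\operatorname{ind}\fG=2-4\ell.
\end{equation}

We need perturbations which are continuous under weak convergence. Take a smooth path $\gamma$ in $X$ and a frame along it. For $y',y$ in small balls about its endpoints, written in normal coordinates, consider the path $t\mapsto\exp_{\gamma(t)}((1-t)y'+ty)$. Let $\operatorname{hol}_A(y',y)$ be parallel transport along it. A \emph{transport section} of $\Phi_i$ is a section of $E$ of the form
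\[
s(y)=\int\operatorname{hol}_A(y',y)\,\theta(y',y)\Phi_i(y')\,dy',
\]
where $\theta(y',y)\in(S_i^+)^*_{y'}$ is smooth and compactly supported. It is a smooth, gauge equivariant function of $(A,\Phi)$ in the $C^0$ topologies. For $y\notin\Sigma$, almost all of these paths avoid $\Sigma$. So under weak convergence, $s$ converges boundedly and pointwise off $\Sigma$.

At each point, the transport sections of $\Phi_i$ span the smallest parallel subbundle containing the values of $\Phi_i$. Call $\xi$ \emph{non-degenerate} if $s_1\wedge s_2\not\equiv0$ for some transport sections $s_i$ of $\Phi_i$. We note the following.
\begin{itemize}
\item The zeros in Lemma~\ref{lem:gap}(2) are non-degenerate.
\item A split configuration is non-degenerate if and only if $\Phi_1\not\equiv0$ and $\Phi_2\not\equiv0$.
\item Weak limits of degenerate configurations are degenerate.
\item The gauge group acts freely on non-degenerate configurations. On the quotient, $S^1$ fixes the split ones and acts freely on the rest.
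\end{itemize}
For the last item, a gauge transformation that undoes $\zeta\in S^1$ is parallel, fixes $\Phi_1$, and multiplies $\Phi_2$ by $\zeta^{-1}$.

An \emph{admissible perturbation} $\fp$ assigns to each configuration, of any level, a continuous element of the target of $\fG$. We require that it be uniformly bounded, equivariant for the gauge group and $S^1$, and smooth in the $C^0$ topologies. We also require that it take weakly convergent sequences to sequences converging pointwise off $\Sigma$. Admissible real functions are defined in the same way.

The map $\fG+\fp$ is Fredholm modulo gauge, with index \eqref{eq:index}. Lemma~\ref{lem:compactness} applies to its zeros, and weak limits of zeros are zeros. When the level does not change, elliptic estimates make the convergence strong modulo gauge.

\begin{lemma}\label{lem:enough}
Let $\xi$ be non-degenerate, and let $e$ be a continuous element of the target. If $\xi$ is split, assume that $e$ is fixed by its stabilizer. Then there is an admissible $\fp$ with $\fp(\xi)=e$ and $\sup|\fp|\leq\sup|e|+1$.
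\end{lemma}

\begin{proof}
At $\xi$, transport sections span $E$ everywhere. So the bundle components of $e$ are finite sums of terms $t\otimes s$ and of skew-Hermitian parts of terms $t\otimes s's^*$, with continuous coefficients $t$. Keeping the coefficients fixed and letting the configuration vary gives a gauge equivariant map. Take its components in $\C\oplus\C^{n-1}$ to be constant.

If $\xi$ is split, only terms of the correct $S^1$-weight are needed. If $\xi$ is not split, the parallel subbundles generated by $\Phi_1$ and $\Phi_2$ are not orthogonal. Then some function $\int_X f\langle s_2,s_1\rangle$ equals $1$ at $\xi$. It has weight $\pm1$, and we multiply each term by it or by its conjugate, as needed, to correct the weight. Finally apply a pointwise radial cut-off to obtain the bound.
\end{proof}

\subsection{Removing the other split solutions.}
Call an admissible $\fp$ \emph{good} if the following hold in the region $\|\Phi\|^2\leq R$.
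\begin{enumerate}
\item[(a)] Every zero of $\fG+\fp$ is non-degenerate and has $\|\Phi\|^2<R$.
\item[(b)] The same is true of the split zeros of type $0$ of $\fG+t\fp$, for all $t\in[0,1]$.
\item[(c)] $\fG+\fp$ has no split zeros of type $v\neq0$.
\end{enumerate}
For split configurations, the bound on $\sup|\Phi|$ and linear elliptic estimates give global $L^p_1$ bounds in Coulomb gauge. So in Lemma~\ref{lem:compactness} only finitely many types occur, and limits preserve the type. It follows from that lemma that goodness is preserved by uniformly small admissible changes of $\fp$.

\begin{lemma}\label{lem:good}
For a suitable $q$, there is a good perturbation.
\end{lemma}

\begin{proof}
\emph{Step 1: finite-dimensional approximation.} Let $v\neq0$ be one of the finitely many types, of level $\geq0$, for which $\fF$ has split zeros. Work with split pairs $(A,\Phi)$ of class $L^2_4$, in Coulomb gauge with respect to a smooth reference connection. The residual gauge group is the torus $\mathbb T^2$. Let $\Omega$ be the open set where $\Phi_1\not\equiv0$, $\Phi_2\not\equiv0$ and $\|\Phi\|^2<R$. Then $\Omega/\mathbb T^2\simeq\mathbb{CP}^\infty\times\mathbb{CP}^\infty$.

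By Lemma~\ref{lem:gap}, $\Omega$ contains all the zeros. So the virtual class of the zero set in $H_*(\Omega/\mathbb T^2)$ is the product of the Seiberg--Witten classes of $K+2v$ and $K'-2v$. By our standing assumption, it vanishes.

Write $\fF=l+c$, where $l=d^+\oplus D$ is linear and $c$ is a polynomial involving no derivatives. Let $V_\lambda$ be the span of the eigenvectors of $ll^*$ with eigenvalue at most $\lambda$. On a fixed ball, the component of $c$ orthogonal to $V_\lambda$ tends to zero in $C^1$ as $\lambda\to\infty$, as a map to $L^2_3$. By the contraction principle, the set $\{\fF\in V_\lambda\}$ is then, within a product of balls, the graph of a small equivariant map over the ball in $l^{-1}V_\lambda$. Intersect this graph with $\Omega$ and divide by $\mathbb T^2$. We get an oriented finite-dimensional manifold, on which $\fF$ is a section of the oriented bundle with fiber $V_\lambda$.

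The zero set of a small generic perturbation of this section represents the virtual class. The same cycle is dual to the localized Euler class in every larger approximation. It bounds a chain in $\Omega/\mathbb T^2$. Enlarge first the ball and then $\lambda$. Projection onto the graph then moves the chain into the approximation, fixing its boundary.

We thus find a compact codimension zero submanifold $Q$ of an approximation, containing all the zeros in its interior, on which $\fF$ has vanishing relative Euler class. We may assume $\dim Q<2\dim V_\lambda$. By Lemma~\ref{lem:obstruction}, for all sufficiently divisible $q$ there is a continuous section $\fq$ over $Q\times D^2$, vanishing on the boundary, such that $(\fF,z^q)+\fq$ has no zeros. Extend $\fq$ by zero to the rest of $\{\fF\in V_\lambda\}\times\C$. Fix one $q$ which works for all these types.

\emph{Step 2: extension to split configurations.} Choose $C_0>\sup|\fq|+1$ for all these types. Let $\cK_v$ be the set of split configurations of type $v$ with $\|\Phi\|^2\leq R$ and $|\fG|\leq C_0$, modulo gauge. It is compact in the $C^0$ topology of the Coulomb gauge. Let $\cK$ be the disjoint union of the finitely many non-empty $\cK_v$ of level $\geq0$.

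For $v$ as in Step 1, the subset $\{\fF\in V_\lambda\}$ of $\cK_v$ is closed, and by elliptic regularity its $C^0$ and $C^\infty$ topologies agree. By Tietze's theorem and averaging over $\mathbb T^2$, extend $\fq$ to $\cK_v$, with values in $V_\lambda\oplus\C$ and with the same bound. Arrange that its support consists of non-degenerate points with $\|\Phi\|^2<R$. Put $\fq=0$ for all other types.

A zero of $\fG+\fq$ of a type treated in Step 1 would have $\fF\in V_\lambda$, which is impossible. So there are no zeros on $\cK\setminus\cK_0$. By compactness, $\|\fG+\fq\|_{L^\infty}\geq\epsilon$ there, for some $\epsilon>0$.

\emph{Step 3: admissible approximation.} Consider $z$ and the $S^1$-invariant functions $\int_X f\langle s,s'\rangle$, where $s,s'$ are transport sections of the same $\Phi_i$. They determine the inner product of each value of $\Phi_i$ with the parallel transport of any other value along any path. If $\Phi_i\not\equiv0$, these numbers determine $L_i$, its connection and $\Phi_i$ up to isomorphism. So they separate a non-degenerate point $\xi\in\cK$ from every other point of $\cK$.

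Let $\xi\in\operatorname{supp}\fq$, and let $O_\xi$ be a neighbourhood of $\xi$ in $\cK$. By compactness, finitely many of these functions separate $\xi$ from $\cK\setminus O_\xi$. Combine them with $\|\Phi\|^2$ and with a function $\int|s_1\wedge s_2|^2$ that is non-zero at $\xi$. We obtain an admissible bump function which equals $1$ near $\xi$. It vanishes on $\cK\setminus O_\xi$, on all degenerate configurations, and wherever $\|\Phi\|^2\geq R$.

Lemma~\ref{lem:enough} gives $\fp_\xi$ with $\fp_\xi(\xi)=\fq(\xi)$ and $|\fp_\xi|\leq C_0$. Choose $O_\xi\subset\cK\setminus\cK_0$ so that $\sup|\fp_\xi-\fq|<\epsilon/2$ on it. Finitely many of the bump functions yield admissible functions $\beta_i\geq0$, with the same vanishing properties, such that $\sum\beta_i\leq1$ with equality on $\operatorname{supp}\fq$. Put $\fp=\sum\beta_i\fp_{\xi_i}$. Then $|\fp|\leq C_0$ everywhere, and $|\fp-\fq|\leq\epsilon/2$ on $\cK$.

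Property (a) follows from Lemma~\ref{lem:gap}, because $\fp$ vanishes on degenerate configurations and where $\|\Phi\|^2=R$. All split zeros of $\fG+t\fp$ with $\|\Phi\|^2\leq R$ lie in $\cK$. So (b) holds because $\fp=0$ on $\cK_0$, and (c) holds by Step 2.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exchange}.}
Let $\fp$ be good. Let $\mathcal M_\ell$ be the set of zeros of $\fG+\fp$ of level $\ell$ with $\|\Phi\|^2\leq R$, modulo gauge. Only finitely many levels are non-empty.

Suppose that the largest non-empty level is $\ell\geq1$. Then $\mathcal M_\ell$ is compact. Configurations of type $0$ have level $0$, so by (c) the circle acts freely on $\mathcal M_\ell$. By Lemma~\ref{lem:enough}, finitely many admissible perturbations span the cokernel of the linearization at all of its points. Add a small generic combination of them to $\fp$. The result is still good, and by Lemma~\ref{lem:compactness} the levels above $\ell$ stay empty and the new zeros of level $\ell$ are near the old ones. By Sard's theorem, $\mathcal M_\ell/S^1$ is now a manifold of dimension $1-4\ell<0$, so it is empty. Repeating this, we may assume that only $\mathcal M_0$ is non-empty. Then $\mathcal M_0$ is compact.

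Choose a finite-dimensional $S^1$-invariant space $H$ of gauge equivariant maps whose values span the cokernels along $\mathcal M_0$. The maps in the first paragraph of the proof of Lemma~\ref{lem:enough} suffice, and they have weights $0,\pm1$. Near $\mathcal M_0\times\{0\}$, the set
\[
\cN=\{([\xi],h):h\in H,\ (\fG+\fp)(\xi)=h(\xi)\}
\]
is a smooth $S^1$-manifold of dimension $\dim H+2$. It is oriented, because the determinant line of $d_A^*\oplus d_A^+$ is orientable \cite[Sec.~3]{Donaldson} and the other summands are complex. The projection $\pi:\cN\to H$ has compact zero set $\mathcal M_0$.

By (c), after shrinking $\cN$, the restriction $\cN^{S^1}\to H^{S^1}$ is a finite-dimensional reduction of the split problem of type $0$, which has index zero. Give the normal bundle of $\cN^{S^1}$ and the moving part of $H$ the complex structures in which $S^1$ has weight one. Their complex ranks are $a+1$ and $a$, for some $a$. The space of non-degenerate split configurations of type $0$ is connected. So the induced orientation of the split problem agrees with the Seiberg--Witten orientation up to one overall sign. By (b) and homotopy invariance, the degree of $\cN^{S^1}\to H^{S^1}$ over the origin is
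\[
\pm q\,SW_X(K)\,SW_X(K')\neq0.
\]

Let $\Theta$ be the equivariant Thom class of $H$, and write $H^*_{S^1}(\mathrm{pt};\Q)=\Q[t]$. Since $\pi^{-1}(0)$ is compact, $\pi^*\Theta$ defines a class with compact support. Its integral over $\cN$ has degree $-2$, so it is zero. But the localization formula \cite{AB} gives
\[
\int_{\cN}\pi^*\Theta=\pm q\,SW_X(K)\,SW_X(K')\,\frac{t^a}{t^{a+1}}\neq0.
\]
This contradiction proves Proposition~\ref{prop:exchange}, and with it Claim~\ref{claim:edges}. \qed

\section{Applications to complexity of $h$-cobordisms.}\label{sec:K3}

\subsection{Two triples of tori.}
Let $X$ be the Kummer surface, the resolution of $T^4/\pm1$. Its exceptional classes $e_p$ are indexed by the points $p\in(\Z/2)^4$ of order dividing two. Let $T_{ij}\subset X$ be the image of a generic translate of the coordinate torus in the directions $i,j$. We use the two triples
\[
\mathcal T_0=\{T_{12},T_{13},T_{23}\},\qquad\mathcal T_1=\{T_{12},T_{13},T_{14}\}.
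\]
Each consists of disjoint embedded tori of square zero, with independent homology classes. Surgery on three tori in the Kummer surface goes back to Gompf and Mrowka \cite{GM}.

Let $I_i\subset H_2(X)$ be the primitive sublattice of rank $3$ containing the classes of $\mathcal T_i$. It is maximal isotropic, so $\Lambda_i=I_i^\perp/I_i$ is an even negative definite lattice of rank $16$.

\begin{lemma}\label{lem:lattices}
The lattices $\Lambda_0$ and $\Lambda_1$ are not isomorphic.
\end{lemma}

\begin{proof}
The classes $e_p$ give sixteen orthogonal vectors of square $-2$ in each $\Lambda_i$. Let $L\subset(\Z/2)^4$ be an affine plane parallel to a torus $T\in\mathcal T_i$. The coordinate torus through $L$ has a sphere as its quotient. Remove its four cone points, and cap the holes with discs in the neighbourhoods of the exceptional spheres. This gives a spherical class $C_L$ with
\[
2C_L=T+\sum_{p\in L}m_pe_p,\qquad m_p\text{ odd}.
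\]
The $m_p$ are odd because each hole is bounded by the essential loop in $\mathbb{RP}^3$. Hence $\Lambda_i$ contains the vector $c_L=\frac12\sum_{p\in L}e_p$, of square $-2$.

For $i=0$, consider the eight points with last coordinate zero. The indicator functions of the six faces of this cube span a $4$-dimensional space over $\Z/2$. So the corresponding $e_p$ and $c_L$ generate a lattice of rank $8$ and determinant $2^8/16^2=1$. It splits off, and $\Lambda_0$ is decomposable.

For $i=1$, any two points are joined by a chain of intersecting planes $L$. In an orthogonal decomposition of an even definite lattice, each vector of square $-2$ lies in one summand. Since $c_L\cdot e_p=-1$ for $p\in L$, all the $e_p$ lie in the same summand. So $\Lambda_1$ is indecomposable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pairs}.}
Let $X_i^g$ be the result of knot surgery on the three tori of $\mathcal T_i$, using the torus knot $T(2,2g+1)$ each time.

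Each torus of $\mathcal T_i$ meets once a spherical cycle which misses the other two, namely the one coming from the complementary coordinate torus through the origin. So at each step the complement of the torus is simply connected. By \cite{FS98} and \cite[Lecture 3]{FS09}, the manifold $X_i^g$ is homeomorphic to $X$. Under the natural identification of the lattices,
\[
SW_{X_i^g}=\prod_{T\in\mathcal T_i}\ \sum_{j=-g}^{g}(-1)^{g-j}e^{2jT}.
\]
Thus $X_i^g$ has simple type and $(2g+1)^3$ basic classes, among them the eight classes $2g\sum_{T\in\mathcal T_i}\pm T$.

The constant self-dual form $dx_{12}+dx_{34}+dx_{13}+dx_{42}+dx_{14}+dx_{23}$ is K\"ahler for a flat complex structure, and is non-zero on all the tori. It induces a symplectic form on $X$, unchanged away from the exceptional spheres. The knot is fibered, so $X_i^g$ is symplectic \cite{FS98}.

Suppose that $X_1^g$ is diffeomorphic to a $k$-fold twist of $X_0^g$, with $2k<g^2$. The diffeomorphism preserves orientation because the signature is non-zero, so it identifies the two lattices. Since $2\chi+3\sigma=0$, Theorem~\ref{thm:inequality} gives
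\[
4g^2\,\Big|\Big(\sum_{T\in\mathcal T_0}\pm T\Big)\cdot\Big(\sum_{T\in\mathcal T_1}\pm T\Big)\Big|\leq8k<4g^2
\]
for all choices of signs. All these products therefore vanish, so $I_0$ and $I_1$ are orthogonal under the identification. Both are primitive and maximal isotropic, so they coincide. This contradicts Lemma~\ref{lem:lattices}, and proves (1).

An $h$-cobordism of complexity $0$ or $2$ would make $X_1^g$ a $k$-fold twist of $X_0^g$ with $k\leq1$. For $g\geq2$ this is excluded by (1), which proves (2). \qed

\section{Proof of Corollary~\ref{cor:corks}.}\label{sec:corks}

Twisting a cork supported by $P_0$ has the same effect as twisting a copy of $P_0$ in its interior. Disjoint corks contain disjoint copies. So twisting $k$ disjoint such corks is a $k$-fold twist, and Theorem~\ref{thm:pairs}(1) gives the first statement.

An embedded boundary sum of $k$ corks contains disjoint copies of its summands, and twisting it amounts to twisting all of them. It therefore does not relate $X_0^g$ and $X_1^g$ once $g^2>2k$. \qed

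\appendix
\section{Topological lemma.}

\begin{lemma}\label{lem:obstruction}
Let $Q$ be a compact manifold, and let $V\to Q$ be an oriented real vector bundle of rank $m$, with $\dim Q<2m$. Let $s$ be a section which has no zeros on $\partial Q$ and whose relative Euler class is torsion. Then there is $q_0\geq1$ with the following property. For every positive multiple $q$ of $q_0$, the restriction of $(s,z^q)$ to $\partial(Q\times D^2)$ extends to a nowhere zero section of $V\oplus\C$ over $Q\times D^2$.
\end{lemma}

\begin{proof}
The obstructions lie in the groups $H^{j+1}(Q\times D^2,\partial;\pi_j(S^{m+1}))$ with $m+1\leq j\leq2m$. The first obstruction is a multiple of the Euler class, so it is torsion. The other groups are finite, by Serre's finiteness theorem.

The fiberwise map $(v,z)\mapsto(v,z^a)$ preserves non-zero vectors, and carries $(s,z^q)$ to $(s,z^{aq})$. It has degree $a$ on the fiber sphere. In our range every element of $\pi_j(S^{m+1})$ is a suspension, so the map acts on this group as multiplication by $a$.

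Suppose $(s,z^q)$ has been extended over the relative $j$-skeleton, and let $a$ be the order of the next obstruction. By naturality, the induced extension of $(s,z^{aq})$ has vanishing obstruction class. Induction on $j$ gives $q_0$. Composing with the same fiberwise maps deals with its multiples.
\end{proof}

\end{document}
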